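\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{main}{Main Theorem}
\numberwithin{equation}{section}
\def\F{\mathbb F}
\def\Z{\mathbb Z}
\def\M{\mathcal M}
\def\Pa{\mathcal P}
\def\End{{\rm End}}
\def\Hom{{\rm Hom}}
\def\Rep{{\rm Rep}}
\def\tr{{\rm tr}}
\def\ep{\varepsilon}
\def\la{\lambda}
\def\si{\sigma}

\begin{document}

\title[Module categories of finite covolume]{On module categories of finite covolume related to finite classical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be one of the groups $SU(N)$, $Spin(2n+1)$, $Sp(2n)$, $O(2n)$, and let $q^2$ be a prime power, assumed to be a square for $Spin(2n+1)$. We construct a unitary module category of $\Rep(K_q)$ whose simple objects are filtrations of a vector space, a Hermitian space or a quadratic space over the field with $q^2$ elements. It has a Markov trace with square summable weights. Thus $q$-deformed compact groups of every classical type and every rank have analogs of non-uniform lattices. These module categories come neither from subgroups of $K$ nor from finite-dimensional representations of coideal subalgebras.
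\end{abstract}
\maketitle

Module categories of $\Rep(K_q)$ play the role of subgroups of the quantum group $K_q$, and one would like to know what kinds of them exist. For $K=SU(2)$ they are classified by weighted graphs \cite{EO}, \cite{DY2}. In higher rank much is known at roots of unity, see \cite{EG}, \cite{CE}. For other $q$, the usual constructions deform $\Rep(H)$ for a subgroup $H\subset K$. This is the case for quantum symmetric pairs \cite{Le}, for the categories classified by Hoshino \cite{Ho}, and for Wenzl's algebras related to $Sp(N-1)\subset SL(N)$ \cite{W}. Wenzl finds his algebras by enlarging the Hecke algebras in such a way that the Markov trace extends, and he asks whether they come from a coideal subalgebra. This leads to two general questions.

(a) Does a module category with a Markov trace have to resemble $\Rep(H)$?

(b) Can it be of finite size for real $q\neq 1$, as it is at roots of unity?

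\noindent To make (b) precise, let $X$ be the set of simple objects, and let $m_W(x,y)$ be the multiplicity of $y$ in $x\otimes W$. We say that the module category has {\it finite covolume} if there are numbers $d_x>0$ with
\begin{equation}\label{covol}
\sum_y m_W(x,y)\,d_y=(\dim_qW)\,d_x\quad\text{for all }x,W,\qquad\qquad \sum_x d_x^2<\infty .
\end{equation}
For $q=1$ and $\Rep(H)$ this says that $H$ is finite. For $q>1$ no deformation of any $\Rep(H)$ has this property. We answer both questions for all classical types.

\begin{main}
Let $Q$ be a prime power and $q=\sqrt Q$. Let $K$ and the $\F_Q$-vector space $E$ be as follows.
$$\begin{array}{ll}
K=SU(N),\ N\geq 2: & \dim E=N,\\
K=Spin(2n+1),\ n\geq 1: & Q\text{ a square, }E\text{ Hermitian of dimension }2n,\\
K=Sp(2n),\ n\geq 2: & E\text{ non-split quadratic of dimension }2n+2,\\
K=O(2n),\ n\geq 3: & E\text{ split quadratic of dimension }2n.
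\end{array}$$
Then $\Rep(K_q)$ has an indecomposable unitary module category $\M(E)$ of finite covolume. Its simple objects are the $\Z$-filtrations of $E$ specified in Sections \ref{secA}--\ref{secB}.
\end{main}

All structure constants are explicit and invariant under the finite group of automorphisms of $E$. The graph of $\M(E)$ is a quotient of a Bruhat--Tits building by a non-uniform lattice, see Section \ref{lattices}.

The closest earlier work we know is that of C.~Jones \cite{Jo} and McGovern \cite{Mc}. They obtain module categories for $SL(N)$ from affine buildings of order $Q$, but over fields of positive characteristic in which $Q=1$. Likewise, Fontaine, Kamnitzer and Kuperberg \cite{FKK} relate undeformed webs to Euler characteristics of configurations of lattices. We count only {\it graded} lattices, with weights, and this gives the quantum group in characteristic zero. For $SU(2)$ our graph is a star with $Q+1$ infinite rays, which is covered by \cite{DY2}. An isolated finite model of type $B_2$ at a real parameter is Jaeger's Higman--Sims model, see \cite{Ku}. Counting flags to obtain Hecke algebras and quantum groups goes back to \cite{Iw} and \cite{BLM}.

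In the first section we reduce the construction to finding one operator on the paths of length two of a graph. The second section treats $SU(N)$. The third section treats $Sp(2n)$ and $O(2n)$ together, by constructing representations of the Birman--Murakami--Wenzl algebras. In the fourth section we use Wenzl's duality for spin representations to treat $Spin(2n+1)$. The last section completes the proof and gives some consequences. We have not been able to treat the exceptional groups.

\section{Module categories from path models}

\subsection{Centralizer algebras}\label{central}
Let $q>1$ and $[k]=(q^k-q^{-k})/(q-q^{-1})$. We normalize $K_q$ so that the roots $\epsilon_i-\epsilon_j$ have parameter $q$. Let $V$ be the spin representation for $Spin(2n+1)$, and the vector representation otherwise. In each case $\End(V^{\otimes r})$ is generated by the translates $b_1,\dots,b_{r-1}$ of one self-adjoint $b\in\End(V^{\otimes 2})$. Distant translates commute, and the following relations hold for $|i-j|=1$.

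(A) For $SU(N)$, $b$ is $[2]$ times the projection onto $\Lambda^2V$. We have $b_i^2=[2]b_i$ and $b_ib_jb_i-b_i=b_jb_ib_j-b_j$, see \cite{Ji}.

(B) For $Spin(2n+1)$, $b$ acts by $\theta_s=(-1)^s[s+\frac12]$ on the $(n-s)$-th exterior power of the vector representation, $0\leq s\leq n$. We have $\prod_s(b_i-\theta_s)=0$ and, by \cite{Wspin},
\begin{equation}\label{iserre}
b_i^2b_j+[2]\,b_ib_jb_i+b_jb_i^2=b_j .
\end{equation}

(CD) For $O(2n)$ put $M=2n$, $\ep=1$. For $Sp(2n)$ put $M=2n+2$, $\ep=-1$. Then $\dim_qV=[M-1]+\ep$, and $b$ is the braiding. Put $\varrho=\ep q^{M-1}$ and define $e$ by $b-b^{-1}=(q-q^{-1})(1-e)$. The braid relations hold, $e_ib_i=\varrho^{-1}e_i$, and $e_ib_j^{\pm1}e_i=\varrho^{\pm1}e_i$. The element $e$ is $\ep\dim_qV$ times the projection onto the trivial representation. See \cite{WBCD}, \cite{Ha}.

Let $A_r$ be the abstract algebra with these generators and relations. Then
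\begin{equation}\label{span}
A_{r+1}=\sum_{k\geq0}A_r\,b_r^k\,A_r .
\end{equation}
This is well known in cases (A) and (CD), see \cite{BW}. In case (B) it follows by induction from the case $r=2$. The associated graded algebra of $A_3$ is a quotient of $U^+_{-q}(\mathfrak{sl}_3)$, which is spanned by the monomials $E_2^aE_{12}^kE_1^c$. Here $E_2^aE_{12}^k$ is a multiple of the twisted commutator $({\rm ad}\,E_1)^k(E_2^{a+k})$, and this gives the case $r=2$.

Put $N=2$ in cases (B) and (CD). In all cases $V$ generates $\Rep(K_q)$, and $\Hom(V^{\otimes a},V^{\otimes a'})=0$ unless $a\equiv a'$ mod $N$. There is an isometry $\iota:{\bf 1}\to V^{\otimes N}$, and $(\iota^*\otimes1)(1\otimes\iota)$ is a scalar $c=\pm1/\dim_qV$. In case (A) its sign is $(-1)^{N-1}$. We write $\tr$ for the unnormalized quantum partial trace over the last tensor factor.

\subsection{Path algebras}
Consider a connected directed graph of bounded degree without multiple edges, with vertex set $X$ and with weights $d_x>0$. We assume that the vertices are colored by $\Z/N$ and that each edge raises the color by one. The $X\times X$-graded Hilbert spaces form a $C^*$-tensor category. Let $H$ be the object with the edges as orthonormal basis. Then $H^{\otimes r}$ has the paths of length $r$ as a basis, and $\Pa_r=\End(H^{\otimes r})$ consists of the bounded operators which preserve both endpoints. Define $\tr:\Pa_{r+1}\to\Pa_r$ by
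$$\tr(a)_{\pi,\pi'}=\sum_{y\to z}\frac{d_z}{d_y}\,a_{\pi z,\pi'z},$$
where $y$ is the common end of $\pi$ and $\pi'$. This is a faithful positive $\Pa_r$-bimodule map. The next statement is a variant of the reconstruction arguments in \cite{KW}.

\begin{proposition}\label{recon}
Let $B\in\Pa_2$ be self-adjoint. Assume that its translates satisfy the relations of $A_r$, and that $\tr f(B)$ equals the scalar $\tr f(b)$ for every polynomial $f$.

(a) There are $*$-homomorphisms $\Phi:\End(V^{\otimes r})\to\Pa_r$ with $\Phi(b_i)=B_i$, and they commute with $\tr$.

(b) Assume also that there is an isometry $\iota':{\bf 1}\to H^{\otimes N}$ with $\iota'\iota'^*=\Phi(\iota\iota^*)$ and $(\iota'^*\otimes1)(1\otimes\iota')=\zeta c$, where $\zeta^N=1$. Then $\Phi$ extends to a unitary tensor functor on $\Rep(K_q)$. This makes the $X$-graded Hilbert spaces an indecomposable unitary module category which satisfies the first condition in \eqref{covol}.
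\end{proposition}

$Proof.$ By \eqref{span}, for each $a\in A_{r+1}$ there is an element of $A_r$ which represents $\tr(a)$ in both representations. Hence the iterated traces of any word agree. Both are faithful and positive, so the two representations have the same kernel. This proves (a).

For (b), multiply $\iota'$ by $\zeta^{-k}$ at the vertices of color $k$, to achieve $\zeta=1$. Given $f:V^{\otimes a}\to V^{\otimes a'}$, take a large $r\equiv a$ mod $N$. Let $J_a=1\otimes\iota\otimes\dots\otimes\iota:V^{\otimes a}\to V^{\otimes r}$, define $J_a'$ likewise from $\iota'$, and put
$$F(f)=J_{a'}'^*\,\Phi(J_{a'}fJ_a^*)\,J_a'.$$
This is independent of $r$. It defines a $*$-functor which extends $\Phi$ and commutes with $1\otimes-$. All morphisms are generated by endomorphisms, the maps $1\otimes\iota$ and their adjoints. So $F$ commutes with $-\otimes1$ provided $F(\iota\otimes1)=\iota'\otimes1$. This follows from the identity $\iota\otimes1=c^{-1}(\iota\iota^*\otimes1)(1\otimes\iota)$, which also holds for $\iota'$. Now extend $F$ to direct sums and summands. The first condition in \eqref{covol} is the equality of the iterated traces of $p$ and $\Phi(p)$, for a projection $p$ with image $W$. \qed

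\subsection{Graded lattices and lifts}\label{lifts}
From now on $Q=q^2$, $\F=\F_Q$ and $R=\F[t]$, with $t$ of degree one. A {\it graded lattice} is an $R$-submodule $x=\bigoplus x_it^i$ of $E[t,t^{-1}]$ with $x_i=0$ for $i\ll0$ and $x_i=E$ for $i\gg0$. It is the same as an increasing $\Z$-filtration of $E$. The {\it degrees} of $x$ are those of a homogeneous basis of $\bar x=x/tx$.

Let $W$ be a graded space. The {\it leading space} of a subspace is the span of the top degree components of its vectors. A {\it lift} of a graded subspace $Y$ is a subspace with leading space $Y$, and similarly for flags. If $W$ has a form which pairs opposite degrees, we only consider totally singular subspaces. Let $\mathcal U$ be the group of automorphisms $g$ of $W$, preserving the form if there is one, for which $g-1$ lowers degrees. By the Bruhat decomposition, the lifts of $Y$ form one $\mathcal U$-orbit. Choose real numbers $\omega(Y)$ whose squares are the numbers of lifts. The functions
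\begin{equation}\label{xi}
\xi_Y=\omega(Y)^{-1}\,{\bf 1}_{\{\text{lifts of }Y\}}
\end{equation}
are an orthonormal basis of the $\mathcal U$-invariant functions. Any operator which commutes with $\mathcal U$ preserves their span.

\section{The groups $SU(N)$}\label{secA}

\subsection{Hecke relations}
Let $Y$ be a graded $R$-module of length two. To a graded composition series with successive factors of degrees $i$ and $j$ we attach the number
\begin{equation}\label{u}
u=\begin{cases}0&\text{if }tY\neq0,\\ q&\text{if }tY=0,\ i>j,\\ q^{-1}&\text{if }tY=0,\ i\leq j.\end{cases}
\end{equation}
If $tY=0$, there are two series if $i\neq j$ and $Q+1$ series if $i=j$. In both cases the numbers $u$ add up to $[2]$. Let $U$ be the matrix with entries $\sqrt{uu'}$, indexed by pairs of series. Then $U^2=[2]U$.

\begin{lemma}\label{hecke}
On the span of the graded composition series $Y_1\subset Y_2\subset Y$ of a module of length three we have $U_1U_2U_1-U_1=U_2U_1U_2-U_2$.
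\end{lemma}

$Proof.$ If $t$ has rank two on $Y$, then $U_1=U_2=0$.

Let $t$ have rank one. Then $U_1$ has rank one and is supported on the series with $Y_2=\ker t$. Also $U_2$ has rank one and is supported on those with $Y_1=tY$. The supports share exactly one series, whose factors have degrees $i+1,j,i$ for some $i,j$. Exactly one of $i+1>j$ and $j>i$ holds, so its two numbers $u$ have product $1$. Hence $U_1U_2U_1=U_1$ and $U_2U_1U_2=U_2$.

Let $t=0$. On functions on all flags of $Y$, let $U_a^0$ be $q^{-1}$ times the sum over the $Q+1$ choices of the $a$-th subspace. These operators satisfy the relation \cite{Iw}. Fix a lift of the other subspace. Then the $a$-th subspace of a graded flag has $qu$ compatible lifts. So $U_a^0$ has matrix $U_a$ in the basis \eqref{xi}, with $\omega>0$. \qed

\subsection{The module category}
Let $X$ be the set of graded lattices modulo multiplication by powers of $t$. Draw an edge $x\to y$ if $x\subset y$ and $y/x$ has length one. The graph is connected, and colored by minus the sum of the degrees. Put
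$$d_x=q^{-\sum_{a<b}|\la_a-\la_b|},$$
where $\la_1,\dots,\la_N$ are the degrees of $x$. The edges leaving $x$ correspond to the homogeneous lines $\ell=ty/tx$ of $\bar x$. If $\ell$ has degree $i$, the edge replaces one degree $i$ by $i-1$. Hence
$$d_y/d_x=q^{1-N}Q^{\dim\bar x_{<i}}=q^{1-N}\cdot\#\{\text{lifts of }\ell\}.$$
Summing over $\ell$ gives $\tr(1)=[N]$. Paths from $x$ to $z$ are graded composition series of $z/x$. So $B=U$ satisfies the relations (A).

Fix $x\to y$ as above. The edges $y\to z$ with $tz\subset x$ correspond to homogeneous lines $\ell'$ of $\bar x/\ell$. Let $j$ be the degree of $\ell'$. The degrees of $y$ are those of $\bar x/\ell$ together with $i-1$. Both for $i>j$ and for $i\leq j$ we find $u\,d_z/d_y=q^{2-N}\#\{\text{lifts of }\ell'\}$. Hence $\tr(U)=[N-1]=\tr(b)$, and Proposition \ref{recon}(a) applies.

The image of $\Phi(\iota\iota^*)$ is the common $[2]$-eigenspace of $U_1,\dots,U_{N-1}$. Paths from $x$ to $t^{-1}x$ are graded flags in $\bar x$. Give a flag with degrees $i_1,\dots,i_N$ the coefficient $q^{\#\{a<b:\,i_a>i_b\}}$, and let $\iota'_x$ be the resulting vector, normalized. By \eqref{u} it lies in that eigenspace. The iterated trace of $\Phi(\iota\iota^*)$ is $1$, and so is that of $\iota'\iota'^*$. Hence these projections are equal. On each edge $(\iota'^*\otimes1)(1\otimes\iota')$ is a nonnegative number. Its square is $c^2$, as we see by applying $\Phi$ to $(p\otimes1)(1\otimes p)(p\otimes1)=c^2p\otimes1$, where $p=\iota\iota^*$. So Proposition \ref{recon}(b) applies with $\zeta=(-1)^{N-1}$.

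\section{The groups $Sp(2n)$ and $O(2n)$}\label{secCD}

Let $E$ have even dimension $M\geq6$ and a nondegenerate quadratic form $\phi$, with polar form $(\ ,\ )$. Put $\ep=1$ if $\phi$ is split and $\ep=-1$ otherwise. The characteristic is arbitrary. We use the standard Gauss sum
\begin{equation}\label{gauss}
\sum_{v\in E}\psi\bigl(a\phi(v)+(v,w)\bigr)=\ep\,Q^{M/2}\,\psi(-\phi(w)/a),\qquad a\in\F^\times,
\end{equation}
where $\psi$ is a nontrivial additive character.

\subsection{The graph}
Let $X$ be the set of self-dual graded lattices $x$ with $\phi(x)\subset R$. Splitting the filtration, we can write $x=\bar x\otimes R$ as a graded quadratic module. The degrees of $x$ have the form $\pm\la_1,\dots,\pm\la_{M/2}$. Fix $\sqrt\ep$ and put
$$d_x=q^{-\sum_{a<b}(|\la_a-\la_b|+|\la_a+\la_b|)},\qquad |x|=\sum_a|\la_a|,\qquad \si_x=(\sqrt\ep)^{|x|}\sqrt{d_x}.$$
Let $\partial(x,y)$ be the length of $(x+y)/x$. We join $x$ and $y$, in both directions, if $\partial(x,y)=1$.

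A neighbor $y$ of $x$ gives a homogeneous singular line $\ell=t(x+y)/tx$ in $\bar x$. This line determines $y$, since the plane $(x+y)/(x\cap y)$ has only two singular lines. Conversely, let $\ell=\F v$ be homogeneous and singular, of degree $i$. Complete $v$ to a homogeneous hyperbolic pair $v,v^*$. Replacing this pair by $t^{-1}v,tv^*$ gives the neighbor $y$. We call $i$ the degree of the edge $x\to y$. The reverse edge has degree $1-i$, and the degrees $\pm i$ of $x$ become $\pm(i-1)$. In particular the graph is colored by $|x|$ mod $2$.

The lifts of $\ell$ are spanned by the vectors
\begin{equation}\label{eichler}
v+w-\phi(w)v^*,\qquad w\in(\langle v,v^*\rangle^\perp)_{<i}.
\end{equation}
Comparing with the definition of $d$, we get
\begin{equation}\label{ratio}
d_y/d_x=q^{2-M}\#\{\text{lifts of }\ell\},\qquad \si_y^2/\si_x^2=\ep\, d_y/d_x .
\end{equation}
There are $q^{M-2}([M-1]+\ep)$ singular lines, so $\tr(1)=\dim_qV$.

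\begin{lemma}\label{geod}
The paths of length $\partial(x,w)$ from $x$ to $w$ correspond to the graded composition series of $(x+w)/x$, via $y\mapsto(x+y)/x$. Moreover $(y+w)/y\cong(x+w)/(x+y)$ for $y$ on such a path.
\end{lemma}

$Proof.$ The module $(x+w)/(x\cap w)$ is the direct sum of the totally singular modules $x/(x\cap w)$ and $w/(x\cap w)$, which are dual to each other. A graded submodule of the second, plus its annihilator in the first, gives a vertex $y$. Conversely, let $\partial(x,y)+\partial(y,w)=\partial(x,w)$. The length of $x/(x\cap y\cap w)$ is at most this sum, so $x\cap w\subset y$. Counting lengths gives $y=(y\cap x)+(y\cap w)$, so $y$ arises as described. The last isomorphism is a surjection between modules of equal length. \qed

Hence the graph is connected and $\partial$ is its path metric. For a path $(x,y,z)$ with $z\neq x$ we have $\partial(x,z)=2$. Let $u(x,y,z)$ be the number \eqref{u} of the corresponding series. Composition factors have the degrees of the edges, minus one. Thus $u(x,y,z)=u(z,y,x)$.Let $y\neq y'$ be neighbors of $x$, with lines $\ell,\ell'$ of degrees $i,j$. Completing these lines to one or two hyperbolic pairs, we see that $t$ kills $(y+y')/y$ exactly if $\ell\perp\ell'$. So
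\begin{equation}\label{uyy}
u(y,x,y')=\begin{cases}0&\text{if }\ell\not\perp\ell',\\ q&\text{if }\ell\perp\ell',\ i+j\leq0,\\ q^{-1}&\text{if }i+j\geq1.\end{cases}
\end{equation}
Suppose that $y,y'$ have a second common neighbor $x'$. We call $(x,y,x',y')$ a {\it proper square} and write
\begin{equation}\label{uv}
u=u(x,y,x'),\quad u'=u(x,y',x'),\quad v=u(y,x,y'),\quad v'=u(y,x',y').
\end{equation}
The edges $y'\to x'$ and $y\to x'$ have degrees $i$ and $j$. We have $uu'=1$ unless $i=j$, when $u=u'=q^{-1}$. Similarly $vv'=1$ unless $i+j=1$, when $v=v'=q^{-1}$. The two exceptions cannot occur together. In $d_xd_{x'}/d_yd_{y'}$ only the term involving both altered degrees survives, and it equals $Q^{\delta_{i,j}-\delta_{i+j,1}}$. Also $|x|+|x'|=|y|+|y'|$. Therefore
\begin{equation}\label{square}
\sqrt{uu'}\,\si_x\si_{x'}=\sqrt{vv'}\,\si_y\si_{y'}.
\end{equation}

\subsection{Random lifts}
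For neighbors $y,y'$ of $x$, let $P(y,y')$ be the probability that independent uniformly chosen lifts of their lines are orthogonal. For an edge of degree $i$ put $\kappa=q$ if $i\leq0$ and $\kappa=q^{-1}$ if $i\geq1$. Reversing the edge inverts $\kappa$.

\begin{lemma}\label{prob}
(a) If $y\neq y'$, then $qP(y,y')=u(y,x,y')$. For three neighbors with linearly independent lines, the three orthogonality events are independent.

(b) $q^{-1}\si_x^2+qP(y,y)\si_y^2=\kappa^{-1}\si_x^2+\kappa\si_y^2$.
\end{lemma}

$Proof.$ (a) Let $v_1,v_2,v_3$ span the lines, with degrees $i_1\geq i_2\geq i_3$, and let $\tilde v_a$ be lifts with leading terms $v_a$. If $i_1+i_a\leq0$, then $(\tilde v_1,\tilde v_a)=(v_1,v_a)$. So assume $i_1\geq1$, and fix $\tilde v_2,\tilde v_3$. Choose $v_1^*$ orthogonal to $v_2,v_3$. For reasons of degree it is orthogonal to $\tilde v_2,\tilde v_3$. Modulo $v_1^*$, the vector $\tilde v_1$ is uniformly distributed in $v_1+\bar x_{<i_1}$. Those of $\tilde v_2,\tilde v_3$ with $i_1+i_a\geq1$ define linearly independent functionals on $\bar x_{<i_1}$, as one sees from leading terms. So their pairings with $\tilde v_1$ are independent and uniform. The same argument applies to two lines, and (a) follows from \eqref{uyy}.

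(b) If $i\leq0$, then $P(y,y)=1$. Let $i\geq1$. Two vectors \eqref{eichler} have pairing $-\phi(w-w')$. The part of $\langle v,v^*\rangle^\perp$ with degrees strictly between $-i$ and $i$ is nondegenerate of type $\ep$, say of dimension $2m$. Lower degrees do not contribute to $\phi(w-w')$. Thus $P(y,y)=Q^{-1}+\ep(Q-1)Q^{-m-1}$. By \eqref{ratio} we have $\si_y^2/\si_x^2=\ep Q^m$, and (b) follows. \qed

\subsection{Generators and quadratic relations}
We define $S,e\in\Pa_2$. On paths from $x$ to $z\neq x$ let $S=U$ and $e=0$. On the paths $(x,y,x)$ let
$$e_{y,y'}=\frac{\si_y\si_{y'}}{\si_x^2},\qquad S_{y,y'}=q^{-1}\delta_{y,y'}+qP(y,y')\frac{\si_y\si_{y'}}{\si_x^2}.$$
Both are real symmetric. Let $s(x,y,z,y')$ be $\si_x\si_z$ times the entry of $S$ between $(x,y,z)$ and $(x,y',z)$. It is symmetric in $y,y'$ and in $x,z$. It is also invariant under rotation:
\begin{equation}\label{rot}
s(x,y,z,y')=s(y,x,y',z).
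\end{equation}
For proper squares this is \eqref{square}. If exactly one of $x=z$, $y=y'$ holds, it is Lemma \ref{prob}(a). If both hold, it is Lemma \ref{prob}(b).

Put $\delta=1+\ep[M-1]$ and $\mu=[2]+\ep[M-2]$.

\begin{lemma}\label{quad}
We have $e^2=\delta e$, $Se=eS=\mu e$ and $S^2=[2]S+(1+\ep[M-3])e$. For $|i-j|=1$ we have $e_ie_je_i=e_i$ and $S_je_i=S_ie_je_i$.
\end{lemma}

$Proof.$ The first three relations need only be checked on closed paths at $x$. Index matrices by all singular lines of $\bar x$. Let $J$ be the all one matrix, and let $A$ be the matrix of the orthogonality relation, equality included. By \eqref{ratio}, $e$ and $S$ are the matrices of $\ep q^{2-M}J$ and $q^{-1}+\ep q^{3-M}A$ in a basis \eqref{xi}. On functions with sum zero, the eigenvalues of $A$ are $\ep q^{M-2}$ and $-\ep q^{M-4}$. This is the well-known spectrum of the polar graph, shifted by one. So there $S$ has the eigenvalues $[2]$ and $0$. Each singular line is non-orthogonal to $Q^{M-2}$ others. Hence $S$ acts on constants by $q^{-1}+q\delta-\ep q^{M-1}=\mu$. Finally $\mu^2-[2]\mu=(1+\ep[M-3])\delta$.

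The relation $e_ie_je_i=e_i$ is immediate. Apply $S_2$ and $S_1e_2$ to the vector $\sum_y(\si_y/\si_x)(x,y,x,w)$. The coefficients of $(x,y,z,w)$ are $s(y,z,w,x)/\si_x\si_w$ and $s(x,y,z,w)/\si_x\si_w$, which agree by \eqref{rot}. The case with $1$ and $2$ exchanged follows by reversing paths. \qed

Define $g=q+q^{-1}e-S$. Lemma \ref{quad} gives $g^{-1}=q^{-1}+qe-S$, and all relations (CD) for $g$ except the braid relation. It also gives $S_1e_2S_1=S_2e_1S_2$, and $g_ig_je_i=e_je_i$. Put $\Delta=g_2g_1g_2-g_1g_2g_1$. Both terms of $\Delta e_1$ equal $\varrho^{-1}e_2e_1$, so
\begin{equation}\label{cap}
\Delta e_1=0.
\end{equation}
We expand $-g_1g_2g_1$ using Lemma \ref{quad}. We omit multiples of $1$, $S_1S_2+S_2S_1$, $S_1e_2S_1$ and $e_1e_2+e_2e_1$, which are symmetric in the indices. What remains is
$$S_1S_2S_1+(q^2-1)S_1+q^2S_2+e_2S_1+S_1e_2-(q+\ep[M-4])e_1-qe_2 .$$
Hence $\Delta=\Theta_{12}-\Theta_{21}$, where
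$$\Theta_{ij}=S_iS_jS_i-S_i-e_iS_j-S_je_i-\ep[M-4]e_i .$$
This form of the braid relation is the one used by Kauffman and Vogel \cite{KV}.

\subsection{The braid relation}

\begin{proposition}\label{braid} We have $\Delta=0$.
\end{proposition}

$Proof.$ An entry of $\Delta$ is indexed by two paths $(x_1,y_3,x_2,y_1)$ and $(x_1,y_2,x_3,y_1)$. They form a hexagon in which $x_i$ is opposite to $y_i$. Multiply the entry of $\Theta_{12}$ by $\si_{x_1}\si_{y_1}$. By \eqref{rot} the result is
\begin{align*}
\vartheta({\bf x};{\bf y})={}&\sum_\eta\frac{\prod_i s(x_j,y_i,x_k,\eta)}{\si_{x_1}\si_{x_2}\si_{x_3}\si_\eta}
-\sum_i\delta_{x_j,x_k}\frac{\si_{y_i}}{\si_{x_j}}s(x_i,y_j,x_j,y_k)\\
&-\ep[M-4]\,\delta_{x_1,x_2}\delta_{x_1,x_3}\frac{\si_{y_1}\si_{y_2}\si_{y_3}}{\si_{x_1}}.
\end{align*}
Here $\{i,j,k\}=\{1,2,3\}$, and $\eta$ runs over the common neighbors of $x_1,x_2,x_3$. For $\Theta_{21}$ we get $\vartheta({\bf y};{\bf x})$. We must show that $D=\vartheta({\bf x};{\bf y})-\vartheta({\bf y};{\bf x})$ vanishes. It is invariant under simultaneous permutations of the indices, and changes sign if ${\bf x}$ and ${\bf y}$ are exchanged. By \eqref{cap}, therefore:

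$(*)$ If the two vertices next to a vertex $\eta$ of the hexagon coincide, and we let $\eta$ vary, then $\sum_\eta\si_\eta D=0$.

{\it Step 1: some $x_i$ is not adjacent to $y_i$.} We may take $i=1$. Then $\partial(x_1,y_1)=3$, and $e_1,e_2$ vanish on all paths from $x_1$ to $y_1$. So $D=0$ by Lemmas \ref{geod} and \ref{hecke}. From now on every $x_i$ is adjacent to every $y_j$.

{\it Step 2: neither ${\bf x}$ nor ${\bf y}$ is constant.} The hexagon then contains the vertices of a proper square. Since the two exceptions after \eqref{uv} exclude each other, one diagonal pair of this square has only two common neighbors. So we may assume $x_1=x_2=x$ and $x_3=x'\neq x$. Put $y=y_3$, and let $y'\neq y$ be one of $y_1,y_2$. We use the notation \eqref{uv}, with $i,j$ the degrees of $x\to y$ and $x\to y'$. Let $\kappa$ belong to $x\to y$, and write $u_\eta=u(x,\eta,x')$.

For common neighbors $\eta\neq y$ of $x,x'$ we have $s(x,y,x,\eta)=v\si_y\si_\eta$. Their numbers $u_\eta$ add up to $[2]-u=u^{-1}$. With Lemma \ref{prob}(b) we obtain
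\begin{equation}\label{grid}
\vartheta({\bf x};{\bf y})=\sqrt{u_{y_1}u_{y_2}}\;\si_{x'}\si_y\Bigl(\frac vu+u\kappa-1+\frac{u\si_x^2}{\kappa\si_y^2}\Bigr).
\end{equation}

Suppose first that $y_1,y_2,y_3$ are distinct. Then $i=j$, $u=q^{-1}$ and $v=\kappa=1/v'$. Also $\si_x\si_{x'}=q\si_y^2$ by \eqref{square}. The only common neighbors of the $y_a$ are $x$ and $x'$, so
$$\vartheta({\bf y};{\bf x})=\kappa^2\si_y^3/\si_x+\kappa^{-1}\si_y^3/\si_{x'}.$$
This equals \eqref{grid}, since $\kappa[2]-1=\kappa^2$.

Suppose next that $y_1=y_2=y'$. Then \eqref{grid} also applies to $\vartheta({\bf y};{\bf x})$, with the edge $y'\to x'$ in place of $x\to y$. It gives
$$\vartheta({\bf y};{\bf x})=v\,\si_{x'}\si_y\Bigl(\frac{u'}{v'}+v'\kappa-1+\frac{v'\si_{y'}^2}{\kappa\si_{x'}^2}\Bigr).$$
The last terms agree by \eqref{square}. It remains to check that
$$u'(v/u+u\kappa-1)=v(u'/v'+v'\kappa-1).$$
If $uu'=vv'=1$, this says $(u'-v)(u'v-1)=0$, which is true. If $i=j$, then $u=u'=q^{-1}$ and $v=\kappa=1/v'$. If $i+j=1$, then $v=v'=q^{-1}$ and $u'=\kappa=1/u$. In both cases the equation becomes $\kappa[2]-1=\kappa^2$.

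Suppose finally that $\{y_1,y_2\}=\{y,y'\}$. We apply \eqref{grid} to $\vartheta({\bf y};{\bf x})$ with the edge $y\to x$. Using \eqref{square}, we get
$$D=\sqrt{uu'}\,\frac{\si_{x'}}{\si_y}\,(u-v)\Bigl((\kappa-u^{-1})\si_y^2+(\kappa^{-1}-v^{-1})\si_x^2\Bigr).$$
If $u=q$ and $v=q^{-1}$, then $i>j$ and $i+j\geq1$, so $i\geq1$. If $u=q^{-1}$ and $v=q$, then $i\leq j$ and $i+j\leq0$, so $i\leq0$. Thus $u\neq v$ implies $\kappa=v=u^{-1}$, and $D=0$.

{\it Step 3: $x_1=x_2=x_3=x$, and the lines of the $y_a$ are linearly independent.} Put $u_{jk}=u(y_j,x,y_k)$. The only common neighbor of the $y_a$ is $x$, since the common neighbors of $x$ and any other vertex span at most a plane in $\bar x$. Write $s(x,y,x,\eta)=\si_y\si_\eta k(\eta,y)$. The equation $D=0$ becomes
\begin{equation}\label{star}
\sum_\eta\frac{\si_\eta^2}{\si_x^2}\prod_ak(\eta,y_a)=\ep[M-4]+u_{12}+u_{13}+u_{23}+u_{12}u_{13}u_{23}.
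\end{equation}
For arbitrary singular lines put $k^0=qA+\ep q^{M-3}\cdot1$. Then $k(\eta,y)$ is the mean of $k^0(\tilde\eta,\tilde y)$ over the lifts $\tilde y$, for any fixed lift $\tilde\eta$. By \eqref{ratio}, the left side of \eqref{star} is the mean, over independent lifts $\ell_1,\ell_2,\ell_3$, of
\begin{equation}\label{star0}
\ep q^{2-M}\sum_\ell\prod_ak^0(\ell,\ell_a)=\ep q^{5-M}\nu+q\,\alpha_2 .
\end{equation}
Here $\nu$ is the number of singular lines orthogonal to the three-dimensional space $L=\ell_1+\ell_2+\ell_3$. The $\alpha_r$ are the elementary symmetric functions of the three numbers $A(\ell_j,\ell_k)\in\{0,1\}$.

Let $Z$ be the number of singular vectors in $L$, zero included. It is $Q^2$ if no two of the $\ell_a$ are orthogonal, $Q^3$ if all pairs are, and $2Q^2-Q$ otherwise. Thus
$$Z-Q^2=Q(Q-1)(\alpha_1-\alpha_2+Q\alpha_3).$$
Summing \eqref{gauss} over $a$ and over $w\in L$ shows that $L^\perp$ contains $Q^{M-4}+\ep Q^{M/2-3}(Z-Q^2)$ singular vectors. So
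$$\nu=q^{M-5}[M-4]+\ep q^{M-4}(\alpha_1-\alpha_2+Q\alpha_3),$$
and \eqref{star0} equals $\ep[M-4]+q\alpha_1+q^3\alpha_3$. By Lemma \ref{prob}(a), its mean is the right side of \eqref{star}.

{\it Step 4: the remaining hexagons with $x_1=x_2=x_3=x$.} If $y_1=y_2\neq y_3$, apply $(*)$ to the vertex $x_3$. All other terms vanish by Steps 1 and 2, so $D=0$. If $y_1=y_2=y_3$, apply $(*)$ to $y_3$.

Finally let the lines of the $y_a$ be distinct but dependent. They then lie in a totally singular plane of a single degree. Apply $(*)$ to $y_3$. Only the $Q-1$ lines of this plane other than those of $y_1,y_2$ can contribute. They are permuted transitively by graded isometries fixing $x,y_1,y_2$. So their contributions are equal, and hence zero. \qed

\subsection{The module category}
We have shown that $B=g$ satisfies (CD). Both in $\Pa_3$ and in $\End(V^{\otimes3})$ we have $e_2f(B_1)e_2=\ep\,\tr(f(B))\,e_2$, with $b$ in place of $B$ in the second case. Every $f(B)$ is a combination of $1,e,B$. So the relations determine $\tr f(B)$, and Proposition \ref{recon}(a) applies. Put
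$$\iota'_x=(\dim_qV)^{-1/2}\sum_y(\si_y/\si_x)\,(x,y,x).$$
Then $\iota'\iota'^*=e/\delta$ and $(\iota'^*\otimes1)(1\otimes\iota')=\ep/\dim_qV$. So Proposition \ref{recon}(b) applies as well.

\section{The groups $Spin(2n+1)$}\label{secB}

In this section $q$ is a prime power, and $E$ is Hermitian of dimension $2n$ over $\F_{q^2}$.

\subsection{Dual polar graphs}
Let $W$ be Hermitian of dimension $2m$. Two Lagrangians are adjacent if they meet in a hyperplane. We use the following facts about this graph, see \cite[\S9.4]{BCN}.

The Lagrangians through an isotropic space of dimension $m-1$ form a {\it line}, which has $q+1$ points. Each point is on $(Q^m-1)/(Q-1)$ lines. Two points at distance two have $Q+1$ common neighbors. All of these lie in the generalized quadrangle of order $(q,q^2)$ formed by the Lagrangians through their intersection. For isotropic $I$ and any point $Z$ there is a point $G\supset I$, the {\it gate}, such that $\partial(Z,Y)=\partial(Z,G)+\partial(G,Y)$ for all $Y\supset I$. The eigenvalues of the adjacency matrix $A$ are
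$$\bigl(q(Q^{m-j}-1)-(Q^j-1)\bigr)/(Q-1),\qquad 0\leq j\leq m .$$
Put
$$\hat A=A+\frac1{q+1},\qquad B^0=(-1)^mq^{1/2-m}\hat A.$$
The eigenvalues of $B^0$ are $(-1)^m[m+\frac12-2j]$, that is, $\theta_0,\dots,\theta_m$. The eigenspace of $\theta_m$ consists of the constants.

\begin{lemma}\label{dual}
(a) Let $T$ be multiplication by $Y\mapsto(-q)^{\dim Y\cap Z}$, for a fixed Lagrangian $Z$. Then $(B^0)^2T+[2]B^0TB^0+T(B^0)^2=T$.

(b) Let $\ell$ be an isotropic line, let $B'$ be the operator $B^0$ for $\ell^\perp/\ell$, and let $T$ be extension by zero from the Lagrangians containing $\ell$. Then $(B^0)^2T+[2]B^0TB'+TB'^2=T$.
\end{lemma}

$Proof.$ (a) We compute the entries of $\hat A^2T+[2]\hat AT\hat A+T\hat A^2$. By the gate property, the function $T$ has sum zero on each line. With $L=(Q^m-1)/(Q-1)$, the diagonal entry at $Y$ is therefore
$$\Bigl(2qL-[2]L+\frac{2+[2]}{(q+1)^2}\Bigr)T(Y)=q^{2m-1}T(Y).$$
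For adjacent $Y,Y'$ the entry is $(T(Y)+T(Y'))(Q+1-q[2])/(q+1)=0$.

For $Y,Y'$ at distance two, we need that the sum of $T$ over their common neighbors is $-q(T(Y)+T(Y'))$. On their quadrangle we may assume $T=(-q)^{-\partial(G,\cdot)}$, where $G$ is the gate. The possible distances from $G$ to $Y,Y'$ are $(0,2)$, $(1,1)$, $(1,2)$ and $(2,2)$. Both sides are then $-[2]$, $2$, $1-q^{-1}$ and $-2q^{-1}$ respectively. In the last case we use that three pairwise non-collinear points of a quadrangle of order $(q,q^2)$ have $q+1$ common neighbors \cite[1.2.4]{PT}.

(b) Let $\hat A'$ be the operator $\hat A$ for $\ell^\perp/\ell$, and put $P=\hat AT-T\hat A'$. Then $Pf(Y)=0$ if $Y\supset\ell$. Otherwise $Pf(Y)=f(G)$, where $G$ is the gate of $Y$. The claim is equivalent to $\hat AP-QP\hat A'=q^{2m-1}T$. It holds at $Y\supset\ell$, since $Y$ has $q^{2m-1}$ neighbors not containing $\ell$. Let $Y\not\supset\ell$, and consider its neighbors not containing $\ell$. There are $q-1$ of them with gate $G$. For each neighbor $G'\supset\ell$ of $G$ there are $Q$ with gate $G'$, and there are no others. As $q-1+\frac1{q+1}=\frac Q{q+1}$, we get $\hat APf(Y)=Q\hat A'f(G)$. \qed

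Now let $W$ be graded by $\Z$ or by $\Z+\frac12$, the form pairing opposite degrees. Let $Y$ be a graded Lagrangian with degrees $j_1,\dots,j_m$. Its lifts are the graphs of the skew-Hermitian matrices supported where $j_a+j_b>0$. So we may take
$$\omega(Y)=(-q)^{\#\{a<b:\,j_a+j_b>0\}}\,q^{\#\{a:\,j_a>0\}/2}.$$
Let $B$ be the matrix of $B^0$ in the basis \eqref{xi}.

\begin{lemma}\label{entries}
We have $B_{Y,Y}=[\frac12](-q)^{\dim Y_{>0}-\dim Y_{\leq0}}$. For $Y\neq Y'$ the entry is zero unless $I=Y\cap Y'$ is a hyperplane of $Y$. In that case, if $Y/I$ has degree $j$,
$$B_{Y,Y'}=-q^{-\delta_{j,0}/2}\,(-q)^{\dim I_{>j}-\dim I_{\leq-j}}.$$
\end{lemma}

$Proof.$ Two lifts of $Y$ are adjacent if their matrices differ in rank one. Such a difference is supported on the indices with $j_a>0$, so there are $(Q^{\dim Y_{>0}}-1)/(q+1)$ possibilities. This gives the diagonal entry.

Adjacent Lagrangians have adjacent or equal leading spaces. A lift of $Y$ contains $Q^{\dim I_{>j}}$ lifts of $I$. Each of them lies in $q$ lifts of $Y'$ if $j<0$, and in one otherwise. This counts the adjacent pairs of lifts. Taking the geometric mean with the count starting from $Y'$, their number is
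$$\omega(Y)\,\omega(Y')\,(-q)^{\dim I_{>j}+\dim I_{>-j}}\,q^{(1-\delta_{j,0})/2}.$$
The formula follows. \qed

\subsection{The graph}
Let $X$ be the set of graded lattices $x$ whose dual is $t^{-c}x$ for some $c\in\Z$, modulo powers of $t$. The space $\bar x$ is Hermitian. We subtract $c/2$ from its degrees, so that the form pairs opposite degrees. If they are $\la_1,\dots,\la_{2n}$, put
$$d_x=q^{-\frac12\sum_{a<b}|\la_a-\la_b|}.$$
Draw an edge $x\to y$ if $y/tx$ is a graded Lagrangian of $\bar x$. If this Lagrangian has degrees $j_a$, then $y$ has degrees $\pm(j_a-\frac12)$. The reverse edge $y\to tx$ belongs to a Lagrangian with degrees $\frac12-j_a$. The graph is colored by $c$ mod $2$. It is connected, since repeatedly choosing all $j_a\geq0$ leads to the trivial filtration. We have $d_y/d_x=q^{-n^2/2}\omega(y/tx)^2$. Hence
$$\tr(1)=q^{-n^2/2}\prod_{i=1}^n(1+q^{2i-1})=\dim_qV.$$
The paths $(x,y,z)$ with given endpoints correspond to the graded Lagrangians of the subquotient
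$$W(x,z)=(x\cap t^{-1}z)/(z+tx)$$
of $\bar x$. So the matrices $B$ define a self-adjoint element $B\in\Pa_2$. Multiplication by $t$ identifies $W(x,z)$ with $W(z,t^2x)$, degrees included. Thus $B$ is invariant under reversal of paths.

\begin{proposition}
The translates of $B$ satisfy \eqref{iserre}.
\end{proposition}

$Proof.$ By reversal we may take $i=1$, $j=2$. Consider the paths $(x,y,z,w)$ with $x,w$ fixed. The operator $B_1$ does not change $z$. So it suffices to prove the relation for each nonzero block $T$ of $B_2$, which maps the paths through $z'$ to those through $z$.

The vertices $y$ and $w$ give Lagrangians $Y=ty/tz$ and $Z=w/tz$ in $\bar z$. Here $Y$ runs over the graded Lagrangians containing $I=(tz+t^2x)/tz$, and $W=I^\perp/I\cong W(x,z)$. The Lagrangian of $W(y,w)$ which belongs to $z$ is $\bar z/(Y+Z)$. Its degrees in $W(y,w)$ are $\frac12-k_a$, where the $k_a$ are the degrees of $Y\cap Z$. Since $Y\cap Z=(Y+Z)^\perp$, we have for every $k$
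\begin{equation}\label{tele}
\dim(Y\cap Z)_{\leq-k}-\dim(Y\cap Z)_{\geq k}=\dim Y_{\leq-k}+\dim Z_{\leq-k}-\dim\bar z_{\leq-k}.
\end{equation}
Below, a constant is a number independent of $y$.

Let $z=z'$. By Lemma \ref{entries} and \eqref{tele} with $k=\frac12$, the block $T$ is a constant times multiplication by
$$(-q)^{\dim Y_{<0}+\dim(Y_0\cap Z_0)}=(-q)^{\dim Y\cap Z_*},\qquad Z_*=\bar z_{<0}\oplus Z_0.$$
Up to a constant, the exponent is the dimension of the intersection of $Y/I$ with the image of $Z_*\cap I^\perp$ in $W$. This image is a Lagrangian between $W_{<0}$ and $W_{\leq0}$, so it is fixed by $\mathcal U$. Hence $T$ is a multiple of the restriction of an operator as in Lemma \ref{dual}(a).

Let $z\neq z'$. Then $\ell=t(z+z')/tz$ is an isotropic line in $\bar z$, say of degree $k$. The vertex $y$ is adjacent to $z'$ exactly if $\ell\subset Y$. We apply Lemma \ref{entries} with $j=\frac12-k$. By \eqref{tele}, the entry of $T$ at such a $y$ is a constant times
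\begin{equation}\label{weight}
(-q)^{-\dim Y_{>-k}}.
\end{equation}
The lattices $z$, $z'$ and $tx$ are self-dual for the same multiple of the form. So the image of $tx\cap(z+z')$ in the plane $(z+z')/(z\cap z')$ is a graded isotropic line $z_0$.

Suppose that $z_0$ is the line given by $z$. Then $z\subset z'+tx$ and $\ell\not\subset I$. Thus $\ell$ defines an isotropic line of $W$, and $W(x,z')=\ell^\perp/\ell$. Extend $\xi_{Y/(I+\ell)}$ by zero and average over $\mathcal U$. The result is $\xi_{Y/I}$ times $\omega(Y/(I+\ell))/\omega(Y/I)$. This ratio is a constant times \eqref{weight}. Averaging commutes with $B^0$, so the relation follows from Lemma \ref{dual}(b). If $z_0$ is the line given by $z'$, we take adjoints.

Otherwise $z+tx=z'+tx$, so $W(x,z')=W(x,z)$. The plane has three graded lines, which forces $j=0$ and $k=\frac12$. Then $W_{<0}$ is Lagrangian, and \eqref{weight} is a constant times $(-q)^{\dim (Y/I)\cap W_{<0}}$. So Lemma \ref{dual}(a) applies again. \qed

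\subsection{The module category}
We show that the relations determine the partial traces. Work in either of the two representations of $A_3$, and let $P_s$ be the spectral projection of $b_2$ for $\theta_s$. The roots of $X^2+[2]\theta_sX+\theta_s^2-1$ are $\theta_{s\pm1}$, and $\theta_{-1}=\theta_0$. So \eqref{iserre} with $i=2$ gives $P_sb_1P_{s'}=0$ unless $|s-s'|=1$ or $s=s'=0$. Put $L_s=P_{s-1}b_1P_s$ and $L_{n+1}=0$. For $1\leq s\leq n$, relation \eqref{iserre} with $i=1$ gives
$$(\theta_s-\theta_{s-2})L_s^*L_s+(\theta_s-\theta_{s+2})L_{s+1}L_{s+1}^*=\theta_sP_s .$$
By downward induction, $L_s^*L_s$ acts on the image of $L_{s+1}\cdots L_nP_n$ by a scalar depending only on $s,n,q$. Hence $P_nb_1^kP_n=\tau_kP_n$ for $k\leq n$, with the same scalars $\tau_k$ in both representations. Higher powers of $b_1$ are combinations of these.

In the path model, the $\theta_n$-eigenspace of $B$ is spanned by the vectors $\sum_y\omega(y/tx)(x,y,tx)$. Let $\iota'_x$ be their normalizations. Their coefficients have squares $d_y/(d_x\dim_qV)$. So in both representations $P_nf(b_1)P_n=\tr(f(b))P_n/\dim_qV$, and Proposition \ref{recon}(a) applies. Exactly one of $j_a+j_b$ and $1-j_a-j_b$ is positive. Thus $(\iota'^*\otimes1)(1\otimes\iota')=(-1)^{n(n-1)/2}/\dim_qV$, and Proposition \ref{recon}(b) applies as well.

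\section{Conclusions and future research}

\subsection{Proof of the Main Theorem}
In each case we have obtained a module category $\M(E)$ which satisfies the first condition in \eqref{covol}. There are at most $|GL(E)|$ filtrations with given degrees. Modulo shifts, the number of lists of degrees with $\la_{\max}-\la_{\min}=k$ is polynomially bounded in $k$. For these we have $d_x^2\leq q^{-k}$. Hence $\sum_xd_x^2<\infty$. \qed

\subsection{Markov traces and ergodic actions}
Let $o$ be the trivial filtration, so that $d_o=1$. Put ${\rm vol}=\sum_xd_x^2$.

\begin{corollary}
Let $K$ and $q$ be as in the Main Theorem.

(a) The algebras $C_r=\End(o\otimes V^{\otimes r})$ contain $\End(V^{\otimes r})$. They have compatible faithful positive traces $\tau$ which extend the Markov trace and satisfy $\tau(af(b_r))=\tau(a)\tau(f(b_r))$ for $a\in C_r$.

(b) $\M(E)$ does not have the fusion rules of $\Rep(H)$ for a closed subgroup $H\subset K$. Nor is it a category of finite-dimensional modules of a coideal subalgebra.

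(c) $K_q$ acts ergodically on a unital $C^*$-algebra in which, for every $W$, the multiplicity of $W\otimes W^*$ is at least $(\dim_qW)^2/{\rm vol}$.

(d) No module category of $\Rep(K_q)$ with finitely many simple objects satisfies \eqref{covol}.
\end{corollary}

$Proof.$ For (a), normalize the iterated partial trace at $o$.

In the categories named in (b), the ordinary dimensions form a positive eigenvector of $m_V$ and of its transpose, with eigenvalue $\dim V$. So $\|m_V\|\leq\dim V$ by Schur's test. But \eqref{covol} gives $\|m_V\|\geq\dim_qV>\dim V$.

By \cite{DY1}, the pair $(\M(E),o)$ corresponds to an ergodic action with multiplicities $m_W(o,o)$. We have $m_{W\otimes W^*}(o,o)=\sum_ym_W(o,y)^2$. So (c) follows from \eqref{covol} and the Cauchy--Schwarz inequality.

In (d), $\dim_qV$ would be an eigenvalue of an integer matrix. It is not an algebraic integer, because the lowest power of $q$ in it is negative and has coefficient one. \qed

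\subsection{Relation to arithmetic lattices}\label{lattices}
The following explanation is not needed for the proofs. Let $G$ be the algebraic group of automorphisms of $E$, over its field of definition $k$. Let $\Gamma$ be the kernel of $G(k[t^{-1}])\to G(k)$. By the Birkhoff decomposition, the graded lattices represent the $\Gamma$-orbits on all lattices of the same kind in $E((t))$. The neighbors of $x$ in the orbit of $y$ are the lifts of the edge $x\to y$. We have seen that their number is a fixed multiple of $d_y/d_x$. So the normalized Hecke operator on $\Gamma$-invariant functions is conjugate to the adjacency matrix of our graph. In this sense $\M(E)$ categorifies a Hecke operator on bundles over the projective line, with level structure at one point.

\subsection{Open problems}
We expect that $W\mapsto m_W$ agrees with the Satake isomorphism for all $W$. The multiplicities $m_W(o,o)$ would then be Kostka--Foulkes polynomials evaluated at the parameters of the building. The same pattern predicts module categories for $E_6$, $E_7$ and $E_8$ from the split finite groups, for $F_4$ from ${}^2E_6$, and for $G_2$ from ${}^3D_4$. We have not proved these statements. It would also be interesting to know for which other $q>1$ a quantum group of higher rank has a module category of finite covolume.

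\end{document}
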